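\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\vac{\mathbf 1}
\def\ve{\varepsilon}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cQ{{\mathcal Q}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\bV{\overline{\mathcal V}}
\def\gg{{\mathfrak g}}
\def\gh{{\mathfrak h}}
\def\gp{{\mathfrak p}}
\def\gsl{{\mathfrak{sl}}}
\def\gsp{{\mathfrak{sp}}}
\def\gso{{\mathfrak{so}}}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Aut}{Aut}
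\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\pagestyle{plain}

\title{Reductive orbifolds of simple vertex algebras and of minimal $\cW$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be a simple, strongly finitely generated vertex (super)algebra which is graded by $\frac12\Z_{\geq0}$ with $\cV_0=\C$. We show that for every reductive group $G$ of automorphisms, the orbifold $\cV^G$ is strongly finitely generated, and every isotypic component of $\cV$ is $C_1$-cofinite over it. This solves the vertex algebra Hilbert problem, which Riesen recently settled for finite $G$. For the universal minimal $\cW$-algebra at any noncritical level and any reductive $G\subset G^\natural_0$, we show that $\cW^k(\gg,e_{-\theta})^G$ is strongly finitely generated if and only if $G$ acts with finite kernel on the simple quotient. This determines the exceptional levels in a theorem of Arakawa, Creutzig, Kawasetsu and Linshaw. We obtain the same results for cosets of Heisenberg algebras. Finally, we give cosets of nonabelian affine vertex algebras at positive shifted level which are not strongly finitely generated.
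\end{abstract}

\maketitle

\section{Introduction}
Hilbert proved that the invariants of a reductive group in a finitely generated commutative $\C$-algebra are finitely generated. The {\it vertex algebra Hilbert problem} \cite{LI,CLI} asks for the analogous statement: if $\cV$ is a simple, strongly finitely generated vertex algebra and $G$ is a reductive group of automorphisms, is the orbifold $\cV^G$ strongly finitely generated? Some hypothesis like simplicity is needed, since the statement fails for commutative vertex algebras even when $G=\Z/2\Z$. When it holds, it is because of quantum corrections to the relations of classical invariant theory, as was observed in \cite{BFH}.

For groups of positive dimension, the known results concern particular families. Free field algebras were treated by Linshaw and by Creutzig and Linshaw; see \cite{LI,CLI} and the references there. By passing to a free field limit, strong finite generation at {\it generic} level was then proven for affine vertex algebras \cite{LII}, for minimal $\cW$-algebras \cite{ACKL}, and for all $\cW$-algebras \cite{CLII}. This method does not tell whether a given level is generic, so it does not apply directly to the simple quotients at special levels. The generic levels have been found by explicit computation in some examples, such as \cite{ACL,Al,AW}. For {\it finite} groups, Riesen \cite{R} recently solved the problem for all simple, strongly finitely generated, $\Z_{\geq0}$-graded vertex algebras with $\cV_0=\C$.

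\subsection{The Hilbert problem}
Throughout, vertex algebras may be superalgebras. We call $\cV$ {\it connected} if it is $\frac12\Z_{\geq 0}$-graded with $\cV_0=\C\vac$; no conformal vector is required. Then $\cV$ has a unique simple graded quotient $\bV$. Our first main result is the following.

\begin{thm}\label{thm:hilbert}
Let $\cV$ be a connected, strongly finitely generated vertex algebra, and let $G$ be a reductive group of automorphisms of $\cV$. Suppose that $\cV$ is simple, or more generally that $G$ acts faithfully on $\bV$. Then $\cV^G$ is strongly finitely generated, and each $G$-isotypic component of $\cV$ is a $C_1$-cofinite $\cV^G$-module.
\end{thm}

For example, every reductive orbifold of a simple affine vertex algebra $L_k(\gg)$ or a simple $\cW$-algebra $\cW_k(\gg,f)$ is strongly finitely generated, at every level. The proof gives an explicit bound on the weights of the generators; see Remark \ref{rem:bound}.

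\subsection{Minimal $\cW$-algebras}
Let $\gg$ be a basic simple Lie (super)algebra with an $\gsl_2$-triple inducing a minimal gradation. Let $\gg^\natural$ be the centralizer of the triple, $\gg^\natural_0$ its even part, and $G^\natural_0\subset\Aut(\gg)$ the corresponding connected group. Theorem 1.2 of \cite{ACKL} states that for reductive $G\subset G_0^\natural$, the orbifold $\cW^k(\gg,e_{-\theta})^G$ is strongly finitely generated outside an unspecified finite set of levels. Our second main result identifies the noncritical levels in this set.

\begin{thm}\label{thm:minimal}
Let $k\neq-h^\vee$. Let $G\subset\Aut(\gg)$ be a reductive group which fixes the $\gsl_2$-triple and satisfies $\Lie(G)\subset\gg^\natural_0$. Then $\cW^k(\gg,e_{-\theta})^G$ is strongly finitely generated if and only if the kernel of the action of $G$ on the simple quotient $\cW_k(\gg,e_{-\theta})$ is finite.
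\end{thm}

\subsection{The exceptional levels}
Suppose that $\gg$ is not $\gsl_2$ or $\gsl(n+2|n)$. Then $\gg^\natural$ is the direct sum of its center and its simple ideals, and each summand $\gg^\natural_{(i)}$ generates an affine vertex algebra of some level $k_i$. Let $p(k)$ be the quadratic polynomial of \cite{AKMPP} whose noncritical roots are the collapsing levels.

\begin{cor}\label{cor:levels}
For such $\gg$, and for $k$ and $G$ as in Theorem \ref{thm:minimal}, $\cW^k(\gg,e_{-\theta})^G$ fails to be strongly finitely generated if and only if both of the following hold.
\begin{itemize}
\item[(a)] $p(k)=0$.
\item[(b)] $\Lie(G)$ contains a nonzero element of the sum of the center of $\gg^\natural$ and the simple ideals with $k_i=0$.
\end{itemize}
\end{cor}

So there are at most two exceptional levels, and none if $G$ is finite. When $\gg$ is a Lie algebra and $G=G^\natural_0$, they are exactly the following.
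$$\begin{array}{c|c|c|c}
\gsl_n,\ n\geq3&\gso_n,\ n\geq 7&\gsp_{2n},\ n\geq2&G_2,F_4,E_6,E_7,E_8\\ \hline
-1,\ -n/2&-2,\ 2-n/2&-1/2&-1-h^\vee/6
\end{array}$$
The same arguments settle the affine case, including the critical level.

\begin{thm}\label{thm:affine}
Let $\gg$ be a simple Lie algebra, let $G\subset\Aut(\gg)$ be reductive, and let $k\in\C$. Then $V^k(\gg)^G$ is strongly finitely generated if and only if $k\neq0$ or $G$ is finite.
\end{thm}

\subsection{Cosets}
These results carry over to cosets of nondegenerate Heisenberg algebras; see Corollary \ref{cor:heis}. For a nonabelian affine subalgebra, the coset is strongly finitely generated at generic level by Theorem 1.3 of \cite{ACKL}. We have not been able to determine the exceptional levels in that case, or to prove the analogue of Theorem \ref{thm:hilbert}. We do show that exceptions occur even when all shifted levels of the affine subalgebra are positive.

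\begin{thm}\label{thm:cosets}
Let $\cC^k$ be the coset of the full affine subalgebra in $\cW^k(\gg,e_{-\theta})$. Then $\cC^k$ is not strongly finitely generated in the following cases.
\begin{itemize}
\item[(a)] $\gg=\gsl_n$ with $n\geq3$, and $k=-1$.
\item[(b)] $\gg=\gsp_4$ and $k=-2$.
\end{itemize}
\end{thm}

Part (a) with $n=4$ disproves the conjecture at the end of Section 6 of \cite{ACKL}. Part (b) shows that $k=-2$ must be excluded from Theorem 1.6(a) of that paper. This level is in fact a zero of the decoupling coefficient $\lambda(k)$ computed there.

\subsection{Methods}
The framework for Theorem \ref{thm:hilbert} is the one in Riesen's paper \cite{R}. One clears the poles of correlation functions, obtains a differential equation from each invariant subset of the inserted fields, and adjoins auxiliary fields which can later be removed through their vacuum expectation value. Riesen's choice of auxiliary fields and his support argument rely on sums over $G$. The new step here is to adjoin a Gram determinant. Cramer's rule then gives a single differential equation, which bounds the degree in one variable at a time. Determinantal relations were used to eliminate generators of free field orbifolds in \cite{BFH,LI}, where their quantum corrections had to be computed. No such computation is needed here.

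Theorem \ref{thm:minimal} requires two further arguments, because vacuum expectation values do not detect the kernel of the action on $\bV$. In Section \ref{sect:finite} we treat a finite kernel by combining Riesen's support argument with a Sugawara-type relation. In Section \ref{sect:levels} we show that a torus in the kernel forces infinitely many generators.

\section{Vertex algebras}
We use the notation $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$ and refer to \cite{K,LL} for background. Let $\cV=\bigoplus_m\cV_m$ be connected and strongly finitely generated, so that $\wt(a_{(n)}b)=\wt a+\wt b-n-1$ and $\dim\cV_m<\infty$. Subspaces and ideals are understood to be graded by weight and parity, and automorphisms preserve both gradings. Reductive groups are complex algebraic groups, possibly disconnected, which act rationally on each $\cV_m$.

We write $\cV_+=\bigoplus_{m>0}\cV_m$, and $\ve:\cV\to\C$ for the coefficient of $\vac$. Let $\cI$ be the maximal proper ideal, so that $\bV=\cV/\cI$. We call $\cV$ simple if $\cI=0$. The ideal generated by a vector $v$ is spanned by the elements $w_{(n)}\partial^jv$; see Proposition 4.5.6 of \cite{LL}. Since $\ve(w_{(n)}\partial v)=n\,\ve(w_{(n-1)}v)$, for homogeneous $v$ we get
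\begin{equation}\label{eq:radical}
v\notin\cI\quad\Longleftrightarrow\quad\ve(Y(w,z)v)\neq0\ \text{ for some } w\in\cV.
\end{equation}

\subsection{Strong generation}\label{sub:strong}
A subspace $U\subset\cV_+$ strongly generates $\cV$ if $\cV$ is spanned by the vectors
$$a[\mathbf j]=(u_1)_{(-j_1-1)}\cdots(u_n)_{(-j_n-1)}\vac,\qquad a=u_1\otimes\cdots\otimes u_n\in U^{\otimes n},\quad \mathbf j\in\Z_{\geq0}^n.$$
We recall the following from \cite{Li}. Let $F^p$ be the span of all $a[\mathbf j]$ with $a\in\cV^{\otimes n}$ and $j_1+\cdots+j_n\geq p$. This filtration is finite on each weight space, and the product $a_{(-1)}b$ makes $\bigoplus_pF^p/F^{p+1}$ a supercommutative associative algebra. If $U$ strongly generates $\cV$, then $F^p/F^{p+1}$ is spanned by the $a[\mathbf j]$ with $a\in U^{\otimes n}$ and $\sum j_i=p$.

The algebra $R_\cV=\cV/F^1$ is Zhu's $C_2$-algebra, and we write $\rho(v)=\bar v$ for the class of $v$. A subspace of $\cV_+$ strongly generates $\cV$ if and only if its image generates $R_\cV$. Equivalently, it spans $\cV_+$ modulo
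$$C_1(\cV)=\operatorname{span}\{a_{(-1)}b,\ \partial a\mid a,b\in\cV_+\}.$$
Following \cite{Mi}, a $\cV$-module $M$ is {\it $C_1$-cofinite} if the vectors $a_{(-1)}m$ with $a\in\cV_+$ and $m\in M$ span a subspace of finite codimension.

\subsection{Correlation polynomials}
Let $U\subset\cV$ be any finite-dimensional subspace, and choose an even integer $r>0$ such that $U$ lies in weights at most $r/2$. Then $(z-w)^r[Y(u,z),Y(v,w)]=0$ for $u,v\in U$. For $a=u_1\otimes\cdots\otimes u_n\in U^{\otimes n}$ put
$$Y(a;z)=Y(u_1,z_1)\cdots Y(u_n,z_n),\qquad\Delta(z)=\prod_{i<j}(z_i-z_j)^r,$$
$$\Phi_a(z)=\Delta(z)Y(a;z)\vac,$$
and extend linearly in $a$. By locality, $\Delta(z)Y(a;z)$ is unchanged, up to the Koszul sign, when the factors and the variables are permuted together. Hence it maps $\cV$ to $\cV[[z]][z_1^{-1},\dots,z_n^{-1}]$, and $\Phi_a(z)\in\cV[[z]]$. We may always split a tensor into parts with a fixed weight and parity in each position. A permutation of positions then produces one overall sign, which plays no role below.

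If $\lambda$ is a linear functional supported on $\cV_N$, then $P^\lambda_a=\lambda(\Phi_a)$ is a homogeneous polynomial, and if it is nonzero,
\begin{equation}\label{eq:degree}
\deg P^\lambda_a=N-\wt a+r\tbinom n2.
\end{equation}
The series $\lambda(Y(a;z)\vac)$ is the expansion of the rational function $F^\lambda_a=P^\lambda_a/\Delta$ in the field $\C((z_1))\cdots((z_n))$. We need the following standard form of associativity.

\begin{lemma}\label{lem:assoc}
For $a\in U^{\otimes m}$ and $b\in U^{\otimes n}$, we have in $\cV((t))[[z,w]]$
$$\Phi_{a\otimes b}(z_1+t,\dots,z_m+t,w)=\prod_{i,j}(t+z_i-w_j)^r\ Y(\Phi_a(z),t)\,\Phi_b(w).$$
\end{lemma}

\begin{proof}
Let $B(z)=\Delta(z)Y(a;z)$, and expand $B(z+t)$ in nonnegative powers of the $z_i$. Its coefficients are fields in $t$. For $v\in\cV$ and large $s$, the product $\prod_i(t+z_i-x)^s$ annihilates $[B(z+t),Y(v,x)]$. By induction on the degree in $z$, each coefficient is therefore local with respect to $Y(v,x)$. Also $B(z+t)\vac=e^{t\partial}\Phi_a(z)$. The uniqueness theorem (Theorem 4.4 of \cite{K}) gives $B(z+t)=Y(\Phi_a(z),t)$. Now apply both sides to $\Phi_b(w)$ and multiply by $\prod(t+z_i-w_j)^r$.
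\end{proof}

For a set $I$ of positions, let $D_I$ be the sum of the partial derivatives in the corresponding variables. For homogeneous $x$ and $v$, $\ve(Y(x,t)v)$ is a multiple of $t^{-\wt x-\wt v}$. So Lemma \ref{lem:assoc} shows that for $I=\{1,\dots,m\}$,
\begin{equation}\label{eq:vacuum}
D_I^{rmn+1}P^\ve_{a\otimes b}=0,\qquad D_I^{rmn}P^\ve_{a\otimes b}=(rmn)!\,P^\ve_a(z)P^\ve_b(w).
\end{equation}
By iteration, for each $d$ there is a differential operator $D$ such that
\begin{equation}\label{eq:pairs}
DP^\ve_{b_1\otimes\cdots\otimes b_d}=\prod_{l=1}^dP^\ve_{b_l}(z_{2l-1},z_{2l})\qquad\text{for all } b_1,\dots,b_d\in U^{\otimes2}.
\end{equation}

\section{Minimal $\cW$-algebras}\label{sect:W}
Let $\gg=\gg_{-1}\oplus\gg_{-1/2}\oplus\gg_0\oplus\gg_{1/2}\oplus\gg_1$ be a minimal gradation with $\gg_{\pm1}=\C e_{\pm\theta}$. We normalize the form by $(\theta|\theta)=2$ and assume $k\neq-h^\vee$. By Theorem 5.1 of \cite{KW}, $\cW^k=\cW^k(\gg,e_{-\theta})$ is freely generated by a conformal vector $T$ and primary fields $J^a$ and $G^u$ of weights $1$ and $3/2$, where $a\in\gg^\natural$ and $u\in\gg_{-1/2}$. In particular, $R_{\cW^k}$ is the free supercommutative algebra on these generators. The $J^a$ generate a universal affine vertex algebra, and
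\begin{equation}\label{eq:ope}
J^a_{(0)}G^u=G^{[a,u]},\qquad G^u_{(0)}G^v=-2(k+h^\vee)(e_\theta|[u,v])\,T+Q_{u,v},
\end{equation}
where $Q_{u,v}$ lies in the affine subalgebra. The form $(e_\theta|[u,v])$ on $\gg_{-1/2}$ is nondegenerate.

An automorphism $\sigma$ of $\gg$ which fixes the $\gsl_2$-triple acts on $\cW^k$ by $T\mapsto T$, $J^a\mapsto J^{\sigma a}$ and $G^u\mapsto G^{\sigma u}$. If $\sigma\neq1$, then $\sigma$ is nontrivial on $\gg_{-1/2}$. Indeed, $\gg_{1/2}=[e_\theta,\gg_{-1/2}]$, and $\gg^\natural$ acts faithfully on $\gg_{-1/2}$ because the kernel is a proper ideal of $\gg$.

Now suppose that $\gg$ is not $\gsl_2$ or $\gsl(n+2|n)$. The level of $\gg^\natural_{(i)}$ is $k_i=k+\frac12(h^\vee-h_i^\vee)$, where $h_i^\vee$ is its dual Coxeter number for the restricted form. We will use Lemma 3.1, Proposition 3.2 and Theorem 3.3 of \cite{AKMPP}, which give the following.

\begin{thm}[\cite{AKMPP}]\label{thm:collapse}
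There is a monic quadratic polynomial $p(k)$, divisible by each $k_i$, such that $G^u_{(2)}G^v=4p(k)(e_\theta|[u,v])\vac$. If $p(k)\neq0$, no nonzero $G^u$ vanishes in $\cW_k(\gg,e_{-\theta})$. If $p(k)=0$, then
$$\cW_k(\gg,e_{-\theta})\cong\bigotimes_{i:\ k_i\neq0}L_{k_i}(\gg^\natural_{(i)}).$$
\end{thm}

The polynomials are listed in Table 4 of \cite{AKMPP}. For $\gsl_n$ one has $p(k)=(k+1)(k+n/2)$, and for $\gsp_4$ one has $p(k)=(k+1/2)(k+2)$.

\section{Orbifolds by reductive groups}\label{sect:reductive}
Let $G$ be a reductive group of automorphisms of $\cV$. Put $\cA=\cV^G$ and
$$\cD=\operatorname{span}\{x_{(-1)}v,\ \partial x\mid x\in\cA_+,\ v\in\cV_+\}.$$
The projection onto the isotypic component $\cV^E$ of an irreducible $G$-module $E$ commutes with the modes of $\cA$. Hence $\cD\cap\cA=C_1(\cA)$, and for nontrivial $E$, $\cD\cap\cV^E$ is spanned by the $x_{(-1)}v$ with $x\in\cA_+$ and $v\in\cV^E$. So the conclusion of Theorem \ref{thm:hilbert} says that each isotypic component of $\cV/\cD$ is finite-dimensional.

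For $N>0$, let $\Lambda_N$ be the space of functionals which are supported on $\cV_N$ and vanish on $\cD$. We call a tensor $a\in\cV^{\otimes n}$ {\it negligible} if $F^\lambda_a=0$ for all sufficiently large $N$ and all $\lambda\in\Lambda_N$. We say that $a$ is {\it invariant on} a set $I$ of positions if it is fixed by $G$ acting diagonally in these positions and trivially in the others. From now on the spaces $U$ are taken to be $G$-stable.

\begin{lemma}\label{lem:reduction}
If every tensor is negligible, then each isotypic component of $\cV/\cD$ is finite-dimensional.
\end{lemma}

\begin{proof}
Let $U\subset\cV_+$ be a finite-dimensional space of strong generators, and let $E$ be irreducible. Regard $W=U\oplus E^*$ as a $G$-module, ignoring parity. By Hilbert's theorem and Weyl's polarization theorem (Theorem 2.5A of \cite{W}), $\operatorname{Sym}(W^{\oplus m})^G$ is generated in degrees at most some $\beta$ which is independent of $m$. Taking multilinear parts, every invariant in $U^{\otimes n}\otimes E^*$ is a sum of products of invariants, each involving at most $\beta$ positions. If $n>\beta$, one factor of each product avoids the last position. Contracting that position with $E$, we see that every tensor in the $E$-isotypic part of $U^{\otimes n}$ is a sum of tensors which are invariant on nonempty proper subsets.

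The $E$-isotypic part of $F^p/F^{p+1}$ is spanned by the $a[\mathbf j]$ with $\sum j_i=p$ and $a$ in the $E$-isotypic part of some $U^{\otimes n}$. If $n>\beta$, then by the above and \S\ref{sub:strong}, $a[\mathbf j]$ is congruent modulo $F^{p+1}$ to a sum of products $x_{(-1)}v$ with $x\in\cA_+$ and $v\in\cV_+$. By descending induction on $p$ in each weight, the $E$-isotypic part of $\cV/\cD$ lies in the span of the $a[\mathbf j]$ with $a\in U^{\otimes n}$ and $n\leq\beta$. These vectors are coefficients of $Y(a;z)\vac$, and $a$ ranges over a finite-dimensional space of negligible tensors. So those of large weight lie in $\cD$.
\end{proof}

The first assertion of the next lemma is the analogue of the partial translation equations of \cite{R}.

\begin{lemma}\label{lem:translation}
Let $\lambda\in\Lambda_N$. If $c\in U^{\otimes(m+n)}$ is invariant on a set $I$ of $m$ positions, then $D_I^{rmn+1}P^\lambda_c=0$. If $c=a\otimes b$ with $a\in(U^{\otimes m})^G$ and $I=\{1,\dots,m\}$, then
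\begin{equation}\label{eq:leading}
D_I^{rmn}P^\lambda_{a\otimes b}=(rmn)!\,\big(P^\ve_a(z)P^\lambda_b(w)+P^\lambda_a(z)P^\ve_b(w)\big).
\end{equation}
\end{lemma}

\begin{proof}
After permuting positions, we may assume that $c=a\otimes b$ as in the second assertion. For $x\in\cA$ and $v\in\cV$ we have
$$\lambda(Y(x,t)v)\in\ve(x)\lambda(v)+\lambda(x)\ve(v)+t^{-1}\C[t^{-1}].$$
This is clear if $x=\vac$. It holds for $x\in\cA_+$ and $v=\vac$ because $\partial\cA\subset\cD$. It holds for $x\in\cA_+$ and $v\in\cV_+$ because $x_{(-j)}v\in\cD$ for all $j\geq1$. The coefficients of $\Phi_a$ lie in $\cA$. So by Lemma \ref{lem:assoc}, $P^\lambda_{a\otimes b}(z+t,w)$ has degree at most $rmn$ in $t$, and the coefficient of $t^{rmn}$ is $P^\ve_aP^\lambda_b+P^\lambda_aP^\ve_b$.
\end{proof}

A {\it dual pair} for an irreducible $G$-module $E$ consists of $G$-maps $\alpha:E\to\cV$ and $\alpha':E^*\to\cV$, each with image in a single weight and parity, such that for some integer $s$,
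$$\ve\big(Y(\alpha'(\varphi),z)\alpha(v)\big)=\varphi(v)z^{-s},\qquad\varphi\in E^*,\ v\in E.$$
In this case $P^\ve_{\alpha'(\varphi)\otimes\alpha(v)}=\varphi(v)(z_1-z_2)^{r-s}$. The next lemma is essentially a theorem of Dong, Li and Mason \cite{DLM}. We include a proof in the generality that we need.

\begin{lemma}\label{lem:dual}
If $G$ acts faithfully on $\bV$, then every irreducible $G$-module has a dual pair.
\end{lemma}

\begin{proof}
Suppose first that $E$ occurs in $\bV$, and lift a homogeneous copy to a map $\alpha:E\to\cV$. By \eqref{eq:radical}, the pairing $\ve(Y(w,z)\alpha(v))$ defines a nonzero $G$-map from some homogeneous subspace of $\cV$ to $E^*$. Any splitting $\alpha'$ gives a dual pair. By \eqref{eq:radical} and skew-symmetry, $E^*$ also occurs in $\bV$.

Next, let $E_1,\dots,E_n$ occur in $\bV$, with dual pairs $(\alpha_i,\alpha_i')$. Let $c\in E_1\otimes\cdots\otimes E_n$ be nonzero, and let $\tilde c$ be its image in $\cV^{\otimes n}$. Choose $\varphi_i\in E_i^*$ with $(\varphi_1\otimes\cdots\otimes\varphi_n)(c)\neq0$, and insert $\alpha_i'(\varphi_i)$ in front of the $i$th position of $\tilde c$. By \eqref{eq:pairs}, the resulting tensor has $P^\ve\neq0$. Moving the inserted factors to the left, we see that some coefficient of $Y(\tilde c;z)\vac$ lies outside $\cI$. Taking this coefficient is a $G$-map in $c$. Therefore every irreducible submodule of $E_1\otimes\cdots\otimes E_n$ occurs in $\bV$.

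Finally, $G$ acts faithfully on a finite-dimensional generating space $W\subset\bV$. Every irreducible $G$-module occurs in some $W^{\otimes i}\otimes(W^*)^{\otimes j}$, and hence in $\bV$.
\end{proof}

We now come to the main step.

\begin{prop}\label{prop:main}
If $G$ acts faithfully on $\bV$, then every tensor is negligible.
\end{prop}

\begin{proof}
It suffices to treat $a=u_1\otimes\cdots\otimes u_n$, where each $u_j$ lies in an irreducible submodule $E_j\subset\cV$ of a single weight and parity. Choose $U$ containing all the $E_j$ and the images of a dual pair for each of them. By \eqref{eq:degree}, it is enough to bound the degree of $P^\lambda_a$ in each variable $z_j$, independently of $N$ and of $\lambda\in\Lambda_N$.

Fix $j$. Write $E=E_j$ and $d=\dim E$, and let $(\alpha,\alpha')$ be the dual pair. Let $\iota\in E^*\otimes E$ be the canonical invariant tensor, and define
$$b_0=\sum_{\sigma\in S_d}\sgn(\sigma)\,\sigma(\iota^{\otimes d})\in(E^*\otimes E)^{\otimes d},\qquad b=(\alpha'\otimes\alpha)^{\otimes d}(b_0).$$
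Here $S_d$ permutes the $d$ copies of $E$. The tensor $b$ is $G$-invariant. Contracting the $d$ adjacent pairs in $b_0$ gives the trace of $\sum\sgn(\sigma)\sigma$ on $E^{\otimes d}$, which is $d!$. So \eqref{eq:pairs} shows that
\begin{equation}\label{eq:gram}
P^\ve_b\neq0.
\end{equation}

Now let $S_{d+1}$ permute the $d+1$ copies of $E$ in $(E^*\otimes E)^{\otimes d}\otimes E$. Since $\bigwedge^{d+1}E=0$, we have Cramer's rule
$$b_0\otimes u_j=-\sum_{\sigma\in S_{d+1}\setminus S_d}\sgn(\sigma)\,\sigma(\iota^{\otimes d}\otimes u_j).$$
In each term on the right, the last position is joined to one of the $E^*$ positions by a copy of $\iota$. The term is therefore invariant on this pair of positions. Attach variables $w_1,\dots,w_{2d}$ to $b$ and $z_1,\dots,z_n$ to $a$. Then $b\otimes a$ is a sum of tensors, each of which is invariant on the positions of $w_{2l-1}$ and $z_j$ for some $l$. By Lemma \ref{lem:translation},
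\begin{equation}\label{eq:cramer}
\prod_{l=1}^d(\partial_{z_j}+\partial_{w_{2l-1}})^M\ P^\lambda_{b\otimes a}(w,z)=0,\qquad M=2r(n+2d-2)+1.
\end{equation}

Apply $(\partial_{w_1}+\cdots+\partial_{w_{2d}})^{2rdn}$ to this equation. Since $b$ is invariant, \eqref{eq:leading} shows that the operator in \eqref{eq:cramer} annihilates
$$P^\ve_b(w)P^\lambda_a(z)+P^\lambda_b(w)P^\ve_a(z).$$
Next apply $\partial_{z_j}^{M'}$ with $M'=r(n-1)+1$, which kills $P^\ve_a$ by \eqref{eq:vacuum}. We obtain
$$\prod_{l=1}^d(\partial_{z_j}+\partial_{w_{2l-1}})^M\Big(P^\ve_b(w)\,\partial_{z_j}^{M'}P^\lambda_a(z)\Big)=0.$$
The component of degree $\deg P^\ve_b$ in $w$ is $P^\ve_b(w)\,\partial_{z_j}^{dM+M'}P^\lambda_a(z)$. By \eqref{eq:gram},
\begin{equation}\label{eq:bound}
\deg_{z_j}P^\lambda_a\leq dM+r(n-1),
\end{equation}
which is independent of $N$ and $\lambda$.
\end{proof}

Theorem \ref{thm:hilbert} follows from Proposition \ref{prop:main} and Lemma \ref{lem:reduction}.

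\begin{remark}\label{rem:bound}
Let $U$ be a space of strong generators, let $d$ be the largest dimension of an irreducible constituent of $U$, and let $\beta$ bound the degrees of the generators of $\operatorname{Sym}(U^{\oplus m})^G$ for all $m$. Suppose that $U$, and dual pairs for its constituents, lie in weights at most $r/2$. Then \eqref{eq:degree} and \eqref{eq:bound} show that $\cV^G$ is strongly generated in weights at most $4r\beta d(\beta+d)$. For $\cW^k(\gg,e_{-\theta})$ with $p(k)\neq0$ we may take $r=4$ by Theorem \ref{thm:collapse}, so the bound does not depend on $k$.
\end{remark}

\section{Finite orbifolds of nonsimple vertex algebras}\label{sect:finite}
Let $K$ be a finite group of automorphisms of a connected, strongly finitely generated vertex algebra $\cV$. We make no assumption on the action of $K$ on $\bV$. For $\sigma\in K$, let $\cI_\sigma$ be the ideal generated by $(1-\sigma)\cV$; it is spanned by the elements $y_{(n)}(1-\sigma)v$. Let $\cQ\subset\cV_2$ be the span of all $J_{(-1)}J'$ and $\partial J$ with $J,J'\in\cV_1$.

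\begin{thm}\label{thm:finite}
Suppose that there is $T\in\cV_2$ such that $T_{(1)}$ acts on each $\cV_m$ by $m$, and $T\in\cI_\sigma+\cQ$ for every $\sigma\neq1$. Then $\cV^K$ is strongly finitely generated.
\end{thm}

We use the notation of Section \ref{sect:reductive} with $G=K$, and put $q=|K|$ and $K^*=K\setminus\{1\}$. Replacing two adjacent factors $u\otimes v$ of a tensor by $u_{(n)}v$ will be called a {\it contraction}. By associativity, it replaces $F^\lambda$ by one of its Laurent coefficients along the corresponding diagonal. So contraction preserves negligibility, and it does not increase the degree of the rational function $F^\lambda$ in any of the other variables.

For $\nu\in\Z_{\geq0}^{K^*}$, let $X(\nu)=\bigotimes_\sigma\cI_\sigma^{\otimes\nu_\sigma}$. We call $\nu$ {\it good} if every tensor in $\cV^{\otimes n}\otimes X(\nu)$ is negligible, for all $n\geq0$. Increasing the entries of $\nu$ preserves this property. By Lemma \ref{lem:reduction}, it suffices to prove that $0$ is good.

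Assume that it is not. Among the elements of $(\Z_{\geq0}\cup\{\infty\})^{K^*}$ which dominate no good index, choose a maximal one $\hat\nu$ by Zorn's lemma. Let $S=\{\sigma\mid\hat\nu_\sigma<\infty\}$ and $S'=K^*\setminus S$. Take $\nu$ equal to $\hat\nu$ on $S$ and sufficiently large on $S'$; if $S$ is empty, take $\nu=0$. Writing $\delta_\sigma$ for the coordinate vectors, we then have:
\begin{itemize}
\item[(i)] $\nu+\delta_\sigma$ is good for every $\sigma\in S$;
\item[(ii)] $\nu^+=\nu+2q\sum_{\sigma\in S'}\delta_\sigma$ is not good.
\end{itemize}
Let $\cJ=\sum_{\sigma\in S}\cI_\sigma$. The following lemma is a version, modulo $\cJ$, of the support argument in \cite{R}. The two tensor decompositions and the half-plane argument in its proof are adapted from there.

\begin{lemma}\label{lem:growth}
Let $c\in\cV^{\otimes n}$ and $a\in X(\nu^+)$. The degree of $F^\lambda_{c\otimes a}$ in each of the first $n$ variables is bounded above, independently of $N$ and of $\lambda\in\Lambda_N$. Moreover, $S$ is not empty.
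\end{lemma}

\begin{proof}
By permutation and contraction, it suffices to consider pure tensors
$$c\otimes b_1\otimes\cdots\otimes b_{2q}\otimes a_0,\qquad b_l=\bigotimes_{\sigma\in S'}(1-\sigma)v_{l,\sigma},\quad a_0\in X(\nu),$$
with $c$ of arbitrary length. Let $P$ be the polynomial $P^\lambda$ of this tensor, and let $B_l$ be the set of positions of $b_l$. Let $M$ exceed all the exponents supplied by Lemma \ref{lem:translation} for tensors of this length.

For vectors $u_\sigma$ indexed by $K$, we have $\sum_{\tau\in K}\bigotimes_{\sigma\in K}(u_\sigma-\tau\sigma u_\sigma)=0$, since each term has a zero factor. (This is Benson's identity from the proof of Noether's degree bound.) Expanding it expresses $q\bigotimes u_\sigma$ as a sum of tensors which are invariant on nonempty subsets. Hence for every set $Z$ of $q$ positions,
\begin{equation}\label{eq:first}
\prod_{\emptyset\neq I\subset Z}D_I^M\,P=0.
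\end{equation}

Next, let $i$ be a position outside $B_l$ and outside $a_0$, with entry $u$. Consider
$$\sum_{\tau\in K}\tau u\otimes\bigotimes_{\sigma\in S'}(\tau v_{l,\sigma}-\sigma v_{l,\sigma}).$$
On expansion, this is a sum of tensors which are invariant on sets $\{i\}\cup I$ with $I\subset B_l$. On the other hand, the terms with $\tau\in S'$ vanish, and the remaining $\tau$ act trivially modulo $\cJ$. So the sum equals $(|S|+1)\,u\otimes b_l$ plus tensors with a factor in $\cJ$. By (i), the latter become negligible when the other factors, which include $a_0$, are restored. Therefore for large $N$,
\begin{equation}\label{eq:second}
\prod_{I\subset B_l}(\partial_{z_i}+D_I)^M\,P=0.
\end{equation}

Let $\xi$ be a common zero of the symbols of the operators in \eqref{eq:first} and \eqref{eq:second}. If $\xi$ had $2q-1$ nonzero coordinates, then $q$ of them would lie in an open half-plane bounded by a line through $0$. This contradicts \eqref{eq:first}. Hence $\xi$ vanishes on at least two of the blocks $B_l$. A position $i$ outside $a_0$ avoids one of these two blocks, so $\xi_i=0$ by \eqref{eq:second}. By the Nullstellensatz, a fixed power of $\partial_{z_i}$ annihilates $P$ for all large $N$. The remaining values of $N$ are covered by \eqref{eq:degree}. This proves the first claim.

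If $S$ were empty, then $\nu=0$, and the bound would hold in every variable. By \eqref{eq:degree} these tensors would be negligible, so $\nu^+$ would be good, contrary to (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We show that $\nu^+$ is good, which contradicts (ii). Let $X$ be the part of $\cV^{\otimes n}\otimes X(\nu^+)$ of total weight at most some fixed number. It is finite-dimensional, and stable under $J_{(j)}$ acting on any one factor, for $J\in\cV_1$ and $j\geq0$. Let $\cM_s$ be the $\C[z]$-span of the series
\begin{equation}\label{eq:series}
J^1_{(-m_1)}\cdots J^p_{(-m_p)}Y(a;z)\vac,\qquad a\in X,\quad J^i\in\cV_1,\quad m_i\geq1,\quad p\leq s.
\end{equation}
Let $\cM=\bigcup_s\cM_s$, and let $\cN\subset\cM$ be the submodule of series which are killed by $\Lambda_N$ for all large $N$. We must show that $\cM=\cN$.

By the commutator formula, $J_{(m)}\cM_s\subset\cM_s$ for $m\geq0$, and the modes in \eqref{eq:series} supercommute modulo $\cM_{p-1}$. Apply Lemma \ref{lem:growth} to $J^1\otimes\cdots\otimes J^p\otimes a$. It shows that the expansion of $F^\lambda$ has bounded total degree in the first $p$ variables. So there is a number $M_s$ such that
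\begin{equation}\label{eq:cutoff}
\text{every $\Lambda_N$ kills \eqref{eq:series} whenever } m_1+\cdots+m_p>M_s.
\end{equation}
In particular, the image of each $\cM_s$ in $\cM/\cN$ is finitely generated.

We claim that $\cM_s\subset\cM_{s-1}+\cN$ for $s\geq q$. Decompose $J^1\otimes\cdots\otimes J^s$ as in the proof of \eqref{eq:first}. It then suffices to treat $\Gamma v$, where $v\in\cM_{s-p}$ and $\Gamma=\sum J^1_{(-m_1)}\cdots J^p_{(-m_p)}$ comes from a $K$-invariant tensor of length $p\geq1$. The vector $x=\Gamma\vac$ lies in $\cA_+$, so $x_{(-1)}v$ is killed by $\Lambda_N$ for $N\neq\wt x$. By the formula for a normally ordered product of fields, $x_{(-1)}-\Gamma$ is a locally finite sum of products of $p$ modes. Each has total weight $\wt x$, and has fewer than $p$ negative modes, all standing on the left. Each such product sends $v$ into $\cM_{s-1}$, and by \eqref{eq:cutoff}, all but finitely many of the results are killed by every $\Lambda_N$. This proves the claim. Hence $\cM/\cN$ is generated over $\C[z]$ by finitely many series $v_1,\dots,v_l$.

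Since $S$ is not empty, we can write $T=\omega+Q$ with $\omega\in\cJ$ and $Q\in\cQ$. For $\lambda\in\Lambda_N$,
$$N\lambda(v_i)=\lambda(\omega_{(1)}v_i)+\lambda(Q_{(1)}v_i).$$
The first term on the right vanishes for large $N$ by (i). The operator $Q_{(1)}$ is a sum of terms $J_{(0)}$ and $J_{(-m)}J'_{(m)}$ with $m\geq0$. By \eqref{eq:cutoff}, only a fixed finite set of these terms contributes. So there is a matrix $\Theta(z)$ over $\C[z]$, independent of $N$ and $\lambda$, such that for large $N$
$$N\lambda(v_i)=\sum_j\Theta_{ij}(z)\lambda(v_j).$$
The $\lambda(v_j)$ lie in a field of iterated Laurent series, and $\det(N-\Theta(z))\neq0$ for all but finitely many $N$. Hence every $v_i$ lies in $\cN$.
\end{proof}

\begin{cor}\label{cor:kernel}
Let $G$ be a reductive group of automorphisms of $\cV$. Suppose that its kernel $K$ on $\bV$ is finite and satisfies the hypothesis of Theorem \ref{thm:finite}. Then $\cV^G$ is strongly finitely generated.
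\end{cor}

\begin{proof}
The algebra $\cV^K$ is strongly finitely generated and maps onto $\bV$. So its simple quotient is $\bV$, on which $G/K$ acts faithfully. Apply Theorem \ref{thm:hilbert} to $\cV^K$ and $G/K$.
\end{proof}

\section{The exceptional levels}\label{sect:levels}
We now show that a torus acting trivially on $\bV$ can obstruct strong finite generation. The tool is the gauge transformation $\exp(sJ_{(1)})$ attached to a weight one field $J$.

\begin{prop}\label{prop:obstruction}
Let $\cV$ be connected and freely generated by a finite-dimensional space $U$, and let $G$ be a group of automorphisms. Let $E\subset U$ be a $G$-stable subspace of a single weight, with a nondegenerate even invariant bilinear form. Suppose that there is an even $J\in\cV_1$ such that
\begin{enumerate}
\item $J_{(0)}$ vanishes on $\cV^G$ and on $\bV$;
\item $J_{(0)}$ restricts to a nonzero diagonalizable operator on $E$ which is skew for the form, and $J_{(1)}E=0$.
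\end{enumerate}
Then $\cV^G$ is not strongly finitely generated.
\end{prop}

\begin{proof}
We have
\begin{equation}\label{eq:gauge}
[J_{(1)},Y(v,z)]=Y(J_{(1)}v,z)+zY(J_{(0)}v,z).
\end{equation}
So $J_{(1)}$ is a locally nilpotent derivation of the vertex algebras $\ker J_{(0)}$ and $\bV$. Let $s$ be a variable. Then
$$\psi=\rho\circ\exp(sJ_{(1)}):\cV^G\to R_\cV[s]$$
sends normally ordered products to products and kills derivatives. Since $\ve\circ\exp(-sJ_{(1)})$ factors through $\bV$, it induces a $\C[s]$-algebra homomorphism $\chi:R_\cV[s]\to\C[s]$. Let $\gp=\ker\chi$. We have $\chi\psi=\ve$, so $\psi(\cV^G_+)\subset\gp$.

Suppose that $\cV^G$ is strongly generated in weights at most $h$. A product of generators of weight greater than $2h$ has at least three factors, so
\begin{equation}\label{eq:cube}
\psi(\cV^G_N)\subset\gp^3\qquad\text{for } N>2h.
\end{equation}
Choose a basis $\{u_i\}$ of $E$ with $J_{(0)}u_i=\mu_iu_i$, and let $\{u^i\}$ be the dual basis. The coefficients of $y(z)=\sum_iY(u_i,z)u^i$ lie in $\cV^G$. By \eqref{eq:gauge},
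$$\psi(y(z))=\sum_ie^{s\mu_iz}\Big(\bar u_i\bar u^i+\sum_{j\geq0}\rho\big((u_i)_{(j)}u^i\big)z^{-j-1}\Big).$$
Put $q_\mu=\sum_{\mu_i=\mu}\bar u_i\bar u^i$. For a nonzero eigenvalue $\mu$, the vectors $u_i$ and $u^i$ in this sum lie in different eigenspaces. So $q_\mu\neq0$ in the free supercommutative algebra $R_\cV$. Choose a product $\delta$ of two partial derivatives in the variables from $E$ such that the scalar $\delta(q_\mu)$ is nonzero for some $\mu\neq0$.

For reasons of weight, $\rho((u_i)_{(j)}u^i)$ has degree at most one in these variables when $j\geq0$. Hence
$$\chi\delta\psi(y(z))=\sum_\mu\delta(q_\mu)e^{s\mu z},$$
which is not a polynomial in $z$. But $\delta(\gp^3)\subset\gp$, so this contradicts \eqref{eq:cube}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Let $K$ be the kernel of $G$ on $\cW_k(\gg,e_{-\theta})$, and suppose first that $K$ is finite. Each $\sigma\neq1$ in $K$ is nontrivial on $\gg_{-1/2}$, so $\cI_\sigma$ contains some nonzero $G^u$. Choose $v$ with $(e_\theta|[u,v])\neq0$. Since $k\neq-h^\vee$, \eqref{eq:ope} gives $T\in\cI_\sigma+\cQ$. So Corollary \ref{cor:kernel} applies.

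Now suppose that $K$ is infinite. It is normal in $G$, hence reductive, so it contains a one-dimensional torus. Let $x\in\gg^\natural_0$ span the Lie algebra of this torus. It acts on $\cW^k$ by $J^x_{(0)}$, and is diagonalizable and nonzero on $\gg_{-1/2}$. Proposition \ref{prop:obstruction} applies with $J=J^x$ and $E=\cW^k_{3/2}$, since $J_{(1)}E\subset\cW^k_{1/2}=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:levels}]
We use Theorem \ref{thm:collapse}. If $p(k)\neq0$, then $\gg_{-1/2}$ embeds in $\cW_k(\gg,e_{-\theta})$, so $K$ is trivial. If $p(k)=0$, then $\Lie(K)$ consists of the elements of $\Lie(G)$ which commute with every $\gg^\natural_{(i)}$ such that $k_i\neq0$. These are the elements described in (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
If $k\neq0$, then $\gg$ embeds in $L_k(\gg)$, and Theorem \ref{thm:hilbert} applies. If $k=0$ and $G$ is finite, apply Theorem \ref{thm:finite} with $T\in\cQ$ the Sugawara vector. If $k=0$ and $G$ is infinite, then $L_0(\gg)=\C$. Proposition \ref{prop:obstruction} applies with $E=\gg$ and with $J$ spanning the Lie algebra of a one-dimensional torus in $G$.
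\end{proof}

\section{Cosets}

\subsection{Heisenberg cosets}
Let $\gh\subset\cV_1$ be an even abelian subalgebra on which the form $J_{(1)}J'$ is nondegenerate, and whose zero modes are diagonalizable on $\cV$. Let $\cH$ be the Heisenberg algebra that it generates. The $\gh$-weights of $\cV$ generate a free abelian group of finite rank, and the dual torus $G_\gh$ acts on $\cV$. By complete reducibility of Fock modules,
$$\cV^{G_\gh}\cong\cH\otimes\Com(\cH,\cV),\qquad R_{\cV^{G_\gh}}\cong\operatorname{Sym}(\gh)\otimes R_{\Com(\cH,\cV)}.$$
So the coset is strongly finitely generated if and only if the orbifold is. This gives the following.

\begin{cor}\label{cor:heis}
\begin{itemize}
\item[(a)] If $\cV$ is simple, connected and strongly finitely generated, then $\Com(\cH,\cV)$ is strongly finitely generated.
\item[(b)] Let $k\neq-h^\vee$, and let $\gh$ be the Lie algebra of a torus in $G^\natural_0$, with nondegenerate form as above. Then $\Com(\cH,\cW^k(\gg,e_{-\theta}))$ is strongly finitely generated if and only if $\gh$ acts faithfully on $\cW_k(\gg,e_{-\theta})$ by zero modes.
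\item[(c)] For every simple Lie algebra $\gg$ and every $k\neq0$, the universal parafermion algebra $\Com(\cH,V^k(\gg))$ is strongly finitely generated.
\end{itemize}
\end{cor}

For $\gg=\gsl_2$, part (c) is known with explicit generators \cite{AW}.

\subsection{Cosets of the full affine subalgebra}
Let $\cV=\cW^k(\gg,e_{-\theta})$ and $\cC=\cC^k$ be as in Theorem \ref{thm:cosets}. All the numbers $k_i+h_i^\vee$ are positive. Let $\{J^a\}$ be a basis of $\gg^\natural$ which is orthonormal for the form $\bigoplus_i(k_i+h_i^\vee)(\cdot|\cdot)$. The Sugawara vector is $S=\frac12\sum_aJ^a_{(-1)}J^a$, and $L=T-S$ lies in $\cC$. Put
$$S_0=S_{(1)}=\Omega+\sum_{m\geq1}\sum_aJ^a_{(-m)}J^a_{(m)},\qquad\Omega=\frac12\sum_aJ^a_{(0)}J^a_{(0)}.$$
The Casimir operator $\Omega$ is diagonalizable with nonnegative eigenvalues, and its kernel consists of the $\gg^\natural$-invariants.

Let $v\neq0$ be a generalized eigenvector of $S_0$ with eigenvalue $0$. Apply modes $J_{(m)}$ with $m>0$ until a nonzero vector killed by all of them is reached. Each such mode lowers the eigenvalue by $m$, and $S_0=\Omega$ on the space of vectors killed by all of them. Since $\Omega$ has no negative eigenvalue, no mode was applied, and $v\in\cC$. Hence $\cV=\cC\oplus S_0\cV$. Let $\pi:\cV\to\cC$ be the projection.

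Extend $\rho$ to an $R_\cV$-linear map $R_\cV\otimes\cV\to R_\cV$, and put $\Xi=\sum_a\bar J^a\otimes J^a_{(1)}$. Let $\pi_0$ be the spectral projection onto $\ker\Omega$, and define $\pi_j=-(j+\Omega)^{-1}\Xi\,\pi_{j-1}$ for $j\geq1$.

\begin{lemma}\label{lem:projection}
We have $\rho\pi=\sum_{j\geq0}\rho\pi_j$ on $\cV$.
\end{lemma}

\begin{proof}
The sum is finite on each vector, and both sides agree with $\rho$ on $\cC$. We have $\rho S_0=\rho(\Omega+\Xi)$ and $\pi_jS_0=(S_0+j)\pi_j$. Hence
$$\sum_j\rho\pi_jS_0=\sum_j\rho\big((j+\Omega)\pi_j+\Xi\pi_j\big)=0,$$
because the sum telescopes. So both sides vanish on $S_0\cV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cosets}]
By Theorem \ref{thm:collapse}, $\bV$ is a rank one Heisenberg algebra in case (a). In case (b) it is $L_{-3/2}(\gsl_2)$, which equals $V^{-3/2}(\gsl_2)$ because $V^\ell(\gsl_2)$ is simple whenever $1/(\ell+2)$ is a positive integer \cite{GK}. Let $\gp=\rho(\cI)$ be the kernel of $R_\cV\to R_{\bV}$. Then $R_{\bV}$ is the polynomial ring on the surviving weight one fields. The module $\gp/\gp^2$ is free over it, with basis given by $\bar L$, the $\bar G^u$, and the remaining weight one fields.

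Since $S_0$ acts on $\bV$ as the weight operator, we have $\cC_+\subset\cI$. Therefore $\rho(C_1(\cC))\subset\gp^2$. It thus suffices to find elements of $\cC$ of arbitrarily large weight whose images are not in $\gp^2$. For $u,v\in\cV_{3/2}$, the coefficients of $Y(u,z)v$ lie in $\cI$, and by \eqref{eq:gauge},
$$J^a_{(1)}Y(u,z)v=zY(J^a_{(0)}u,z)v.$$

(a) Here $\cV_{3/2}\cong\C^{n-2}\oplus(\C^{n-2})^*$. Let $y(z)=\sum_iY(u_i,z)u^i$ for dual bases of the two summands, so that $\Omega y(z)=0$. By \eqref{eq:ope}, the residue of the Laurent polynomial $\rho(y(z))$ involves $\bar T$ linearly, so it is nonzero modulo $\gp^2$. Choose the basis $\{J^a\}$ to consist of a central element $J$ and elements of $\gsl_{n-2}$. The classes of the latter lie in $\gp$, so their terms in $\Xi$ contribute only to $\gp^2$. Also $J_{(1)}y(z)=\gamma z\,y(z)$ with $\gamma\neq0$. Lemma \ref{lem:projection} gives
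$$\rho\pi(y(z))\equiv e^{-\gamma\bar Jz}\rho(y(z))\pmod{\gp^2}.$$
Since $\gp/\gp^2$ is free over $\C[\bar J]$, this series has infinitely many nonzero coefficients.

(b) Here $\cV_{3/2}\cong\C^2$, with basis $G^\pm$. At $k=-2$, the operator products in Section 6 of \cite{ACKL} become
$$G^\pm(z)G^\pm(w)\sim0,\qquad G^+(z)G^-(w)\sim2L(w)(z-w)^{-1}.$$
So the series $y(z)=Y(G^+,z)G^--Y(G^-,z)G^+$, which comes from the alternating tensor, satisfies $\rho(y(z))=4\bar Lz^{-1}$. The series coming from symmetric tensors are mapped by $\rho$ into $\gp^2$.

On these series $\Omega$ acts by $0$ for the alternating tensor and by $4$ for the symmetric ones. The operator $\Xi$ acts through the first tensor factor by $zA$, where $A=\sum_a\bar J^aJ^a_{(0)}$ is a traceless $2\times2$ matrix with $A^2=2\bar S$. A traceless matrix acting on one factor sends the alternating tensor to a symmetric one. Hence $\pi_jy(z)$ comes from a symmetric tensor for odd $j$, and is a multiple of $y(z)$ for even $j$. Lemma \ref{lem:projection} gives
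$$\rho\pi(y(z))\equiv4\bar L\sum_{j\geq0}\frac{(2\bar S)^j\,z^{2j-1}}{\prod_{i=1}^j2i(2i+3)}\pmod{\gp^2}.$$
All these coefficients are nonzero in $\gp/\gp^2$. So $\cC$ needs a strong generator in each weight $2,4,6,\dots$.
\end{proof}

\end{document}
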